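\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{sublem}{Sublemma}[lem]
\newtheorem*{mainlem}{Main lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\en}{\mathcal E}
\newcommand{\conn}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The correlation length of the planar $Q=0$ Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the arboreal gas on $\ZZ^2$, that is, the $Q=0$ Potts model, has exponentially decaying connection probabilities at every inverse temperature $\beta<\infty$. Its correlation length is $\exp((2\pi/3+o(1))\beta)$, as predicted by asymptotic freedom.
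\end{abstract}
\maketitle

\section{Introduction}

Loop-erased random walk describes the branches of the uniform spanning tree, and that tree is the zero temperature state of the Potts model at $Q=0$. At inverse temperature $\beta$ the model is called the \emph{arboreal gas}. It is the random spanning forest $F$ of a finite graph chosen with probability proportional to $\beta^{\#F}$, where $\#F$ is the number of edges. Given their vertex sets, the components are uniform spanning trees, so the paths of $F$ are loop-erased walks in random domains.

The scaling limit at $\beta=\infty$ is well understood. Lawler, Schramm and Werner \cite{LSW04} identified the limit of planar loop-erased walk. Kozma \cite{K02} proved its existence by a local comparison of lattices, which later worked in three dimensions \cite{K07}; see \cite{CLS26} for a characterization of that limit. The physical question behind these works is where the $Q=0$ model is critical and what it looks like there. This leaves the case $\beta<\infty$.

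In dimensions $d\geq3$ there is an infinite tree for large $\beta$ \cite{BCH24}. In the plane, Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS04} mapped the model to the $N$-vector model at $N=-1$ and found it to be perturbatively asymptotically free. As in Polyakov's conjecture for the Heisenberg model \cite{P75}, this predicts a mass gap at every temperature. It also predicts that the correlation length is $e^{2\pi\beta/3}$ up to a power of $\beta$; see \cite{JSS05} for numerics. The best rigorous bound known to us is due to Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS21}. They proved that $\PP(0\conn x)$ decays at least as a small power of $|x|$, and exponential decay was left as a conjecture. Halberstam and Hutchcroft \cite{HH24} gave another proof that there is no infinite tree.

We prove the mass gap and the predicted exponential rate, and we find the two-point function below the correlation length:
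\begin{itemize}
\item for every $\beta<\infty$, $\PP(0\conn x)$ decays exponentially in $|x|$;
\item the correlation length $\xi$ satisfies $\beta^{-1}\log\xi(\beta)\to2\pi/3$ as $\beta\to\infty$;
\item if $\beta\to\infty$ and $\beta^{-1}\log|x|\to s<2\pi/3$, then
\[
\PP(0\conn x)\to\Big(1-\frac{3s}{2\pi}\Big)^{2/3}.
\]
\end{itemize}
The exact statement is in chapter \ref{ch:limit}.

\subsection{About the proof}

Our starting point was the approach of \cite{K02}: use no exact solution, and prove estimates in a square which do not depend on the graph outside it. There are two separate arguments.

The first gives the mass gap. The total weight of all ways to cut a tree in two between given points is $\beta^{-1}$ times an effective resistance. The two pieces are neighbours, and in a planar graph a tree has at most six neighbours on average. Hence resistances inside trees are at most of order $\beta$. But in two dimensions a large tree has large resistance, whether it is thin or fat.

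The second finds the constant. Connection probabilities are expectations for a real field $t$ \cite{BCHS21}, whose fluctuations are governed by the electrical network with conductances $\beta e^{t_x+t_y}$. In the Schr\"odinger variables of Sabot, Tarr\`es and Zeng \cite{STZ17} the law of this field turns out to be log-concave. This gives concentration, and it turns estimates in probability into moment bounds. We then go up in scale. Let $v(s)$ be the variance of $t$ coming from scales below $e^{s\beta}$. A symmetry forces these scales to shift the mean of $t$ by $-\frac32v$. As is classical for weak disorder in the plane \cite{D71}, the effective conductivity is the geometric mean, here $\beta e^{-3v}$. A Ward identity then gives $v'=e^{3v}/2\pi$, and the solution blows up at $s=2\pi/3$. Ward identities and resistances were combined in an induction on scales by Disertori, Spencer and Zirnbauer \cite{DSZ10}, for a related model in three dimensions.

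\subsection{Reading recommendations}

A reader who wants only the mass gap should read chapter \ref{ch:gen} and then chapter \ref{ch:core}. Chapter \ref{ch:net} is the technical part, and its only output is lemma \ref{lem:twopoint}. Its central computation is lemma \ref{lem:step}. Chapter \ref{ch:limit} puts the two arguments together.

\section{\label{ch:gen}Generalities}

\subsection{Notations}

Graphs are finite and may have multiple edges. $\PP$ and $\EE$ refer to the arboreal gas. A \emph{tree} means the vertex set of a component of $F$. The tree containing $x$ is $T_x$, and $x\conn y$ means $y\in T_x$. For a vertex set $S$, $\tau(S)$ is the number of spanning trees of the subgraph induced on $S$, and $\en_S(f)$ is the sum of $(f(x)-f(y))^2$ over the edges of that subgraph.

On $\ZZ^2$, $|\cdot|$ is the Euclidean norm, $\dist$ is the $\ell^\infty$ distance, and $B(x,r)=\{y:\dist(x,y)\leq r\}$. We put
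\[
\partial_af(x)=f(x+e_a)-f(x),\qquad\partial_a^-f(x)=f(x)-f(x-e_a),
\]
$\nabla=(\partial_1,\partial_2)$ and $\Delta=\sum_a\partial_a^-\partial_a$. A flow $j$ has the value $j_a(x)$ on the edge $(x,x+e_a)$, and its divergence is $\sum_a\partial_a^-j_a$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\begin{defn*}
A box $\Lambda\subset\ZZ^2$ is \textbf{regular} in a graph $G$ if it is a set of vertices of $G$, the subgraphs induced on it by $G$ and by $\ZZ^2$ coincide, and all its vertices have degree $4$ in $G$.
\end{defn*}

\subsection{Auxiliary results}

\begin{lem}\label{lem:markov}
Let $\Lambda$ be regular in $G$, and condition on the edges with no endpoint in $\Lambda$. The other edges form the arboreal gas on a graph in which $\Lambda$ is regular. This graph is planar if $G$ is.
\end{lem}

\begin{proof}
Contract the conditioned edges which are present and delete the others.
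\end{proof}

A \emph{split} of a connected set $S$ is an unordered partition into nonempty sets $S_1,S_2$. Its \emph{mass} is $\tau(S_1)\tau(S_2)/\tau(S)$.

\begin{lem}\label{lem:kirch}
Let $S$ be connected, $a,b\in S$, $f(a)=1$ and $f(b)=0$. Let $A\subset S$ contain both ends of every edge in $S$ on which $f$ is not constant. The splits which separate $a$ from $b$, and in which both parts meet $A$, have total mass at least $1/\en_S(f)$.
\end{lem}

\begin{proof}
Let $V$ be the voltage of the unit current from $a$ to $b$ in $S$, with $V(b)=0$. By the all-minors matrix-tree theorem \cite{C82}, $V(x)$ is the mass of the splits separating $\{a,x\}$ from $b$. Let $x$ maximize and $y$ minimize $V$ on $A$. The splits separating $\{a,x\}$ from $\{b,y\}$ have mass at least $M:=V(x)-V(y)$.

Let $\tilde V$ be $V$ truncated to $[V(y),V(x)]$. Then $\en_S(\tilde V)\leq\en_S(\tilde V,V)\leq M$, while $\en_S(\tilde V,f)=\en_S(V,f)=1$. Cauchy--Schwarz gives $M\en_S(f)\geq1$.
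\end{proof}

We use two facts from convex analysis. Pr\'ekopa's theorem \cite{P73} says that marginals of log-concave functions are log-concave. The Brascamp--Lieb inequality \cite{BL76} concerns a probability density $e^{-\Phi}$ on an open convex set, where $\Phi$ is smooth with positive definite Hessian $\Phi''$. It says that $\operatorname{Var}F$ is at most the expectation of $\langle\operatorname{grad}F,(\Phi'')^{-1}\operatorname{grad}F\rangle$.

\section{\label{ch:net}The random network}

Graphs in this chapter need not be planar.

\subsection{A log-concave representation}

Let $W$ be a symmetric nonnegative matrix with zero diagonal, indexed by a finite set $V$. Give each forest the weight $\prod_{xy\in F}W_{xy}$, and let $Z(W)$ be the total weight. For the arboreal gas, $W_{xy}$ is $\beta$ times the number of edges between $x$ and $y$. For $b\in\RR^V$ put $H=\diag(b)-W$, and consider the measure
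\begin{equation}\label{eq:density}
(2\pi)^{-\#V/2}\,\one_{\{H\text{ positive definite}\}}\,(\det H)^{1/2}\,e^{-\langle1,H1\rangle/2}\,db .
\end{equation}
Its density is log-concave. Let $I(W)$ be its mass, and let $\bP,\bE$ refer to the normalized measure. With the exponent $-\frac12$ on the determinant this is the measure of \cite{STZ17}.

For $o\in V$ let $\gamma_o=1/H^{-1}(o,o)$. This is $b_o$ minus a function of the other coordinates, and $\det H$ is $\gamma_o$ times such a function. Hence $\gamma_o$ is independent of $(b_x)_{x\neq o}$ and is $\chi^2$ with three degrees of freedom. In particular
\begin{equation}\label{eq:gamma}
\bE\gamma_o=3,\qquad\bE\gamma_o^{-1}=1,\qquad\bE\gamma_o^{1/2}=2\sqrt{2/\pi}.
\end{equation}
The next lemma is a formula of \cite{BCHS21} in different coordinates. We include a direct proof.

\begin{lem}\label{lem:rep}
$I(W)=Z(W)$ and $\bE H^{-1}(x,y)=\PP(x\conn y)$.
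\end{lem}

\begin{proof}
Fix $x\neq y$ and put $k=\one_x-\one_y$. By (\ref{eq:gamma}),
\begin{equation}\label{eq:dI}
\partial I/\partial W_{xy}=I\cdot\bE(1-H^{-1}(x,y))=\tfrac12I\cdot\bE\langle k,H^{-1}k\rangle .
\end{equation}
Let $W'$ be obtained by identifying $x$ with $y$. The restriction of the form $H$ to vectors which agree at $x$ and $y$ is $H'=\diag(b')-W'$, where $b'_x=b_x+b_y-2W_{xy}$. Use $b'$ and $z=b_x-b_y$ as coordinates, so that $db=\frac12db'\,dz$. The Schur complement in the direction $k$ is
\[
\sigma=\sigma_0-(z-z_0)^2/\gamma'_x,
\]
where $\gamma'_x=1/H'^{-1}(x,x)$ and $\sigma_0,z_0$ depend only on $b'$. We have $\det H=\frac14\sigma\det H'$ and $\langle k,H^{-1}k\rangle=4/\sigma$.

If $H'$ is positive definite then $\sigma_0>0$. Indeed, let $h$ be the positive vector $H'^{-1}1$, lifted to $V$. For a suitable $z$ all entries of $Hh$ are positive, and this makes $H$ positive definite. Thus $\int_{\sigma>0}\sigma^{-1/2}dz=\pi\sqrt{\gamma'_x}$. By (\ref{eq:gamma}), the right side of (\ref{eq:dI}) equals $I(W')$.

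Also $\partial Z/\partial W_{xy}=Z(W')=Z(W)\PP(x\not\conn y)$, and $I(0)=Z(0)=1$. Induction on $\#V$ gives $I=Z$. The second claim now follows from (\ref{eq:dI}).
\end{proof}

From now on $W$ is connected; otherwise pass to a component. Put $u^o_x=\gamma_oH^{-1}(o,x)$. This is the solution of $Hu=0$ off $o$ with $u_o=1$, so it does not depend on $b_o$. The entry $H^{-1}(x,z)$ is the sum over paths from $x$ to $z$ of $\prod W/\prod b$. Lemma \ref{lem:rep}, and restriction to the paths through $y$, give respectively
\begin{equation}\label{eq:u}
\PP(o\conn x)=\bE u^o_x,\qquad u^x_z\geq u^x_yu^y_z>0 .
\end{equation}

Let $\bP_o$ be the law of $t=\log u^o$ modulo additive constants. We write $u=e^t$ and consider the network with conductances $c_{xy}=W_{xy}u_xu_y$ and Dirichlet energy $\en_c$. A \emph{charge} is a function $\rho$ on $V$ with sum zero. Its potential $h$ solves $\sum_yc_{xy}(h_x-h_y)=\rho_x$, and we put $(\rho,\rho')_*=\langle h,\rho'\rangle$. The principles of Thomson and Dirichlet say that
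\begin{equation}\label{eq:var}
\|\rho\|_*^2=\min_j\sum_ej(e)^2/c_e=\max_f\big(2\langle\rho,f\rangle-\en_c(f)\big),
\end{equation}
where $j$ ranges over flows with divergence $\rho$.

If $u=u^o$ and $f(o)=0$, then $\langle uf,H(uf)\rangle=\en_c(f)$. So the inverse of the restriction of $H$ to $V\setminus\{o\}$ is $u_xu_yg(x,y)$, where $g(x,y)=(\one_x-\one_o,\one_y-\one_o)_*$. In particular
\begin{equation}\label{eq:dt}
\partial t_z/\partial b_y=-u_y^2\,g(y,z).
\end{equation}

\begin{lem}\label{lem:pair}
Let $x\neq y$ and $X=t_y-t_x$. Let $-w$ be the off-diagonal entry of the Schur complement of $H$ onto $\{x,y\}$.
\begin{enumerate}
\item For $t=\log u^x$, the conditional density of $X$ given $(b_z)_{z\neq x,y}$ is proportional to $\exp(-\frac32X-w\cosh X)$. Moreover $1/w=u_xu_y\|\one_x-\one_y\|_*^2$.
\item $d\bP_y/d\bP_x=e^{3X}$.
\item The function $a\mapsto\bP(\log w\leq a)$ is log-concave.
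\end{enumerate}
\end{lem}

\begin{proof}
The conditioning determines $w$. The diagonal entries of the Schur complement are translates of $b_x$ and $b_y$, and they equal $\gamma_x+we^X$ and $we^{-X}$. Substitution in (\ref{eq:density}) gives the density. The formula for $1/w$ follows from $(we^{-X})^{-1}=u_y^2g(y,y)$.

Given the conditioning, $u^x$ and $u^y$ are obtained from their values on $\{x,y\}$ by the same linear map. Under $\bP_y$ the density of $X$ has $+\frac32$ in place of $-\frac32$, with the same normalization. This proves (2).

Finally, $w$ is a sum over paths of log-convex functions $\prod W/\prod b$. So $\log w$ is convex in $b$, and Pr\'ekopa's theorem gives (3).
\end{proof}

Parts (1) and (2), with Cauchy--Schwarz, give for $q>0$
\begin{gather}
\bE_xe^{q|t_y-t_x|}\leq C_q(1+\bE w^{-q}),\label{eq:mom}\\
\bE_xe^{q|t_z-t_x|}\leq\big(\bE_ye^{(2q+6)|t_x-t_y|}\big)^{1/2}\big(\bE_ye^{2q|t_z-t_y|}\big)^{1/2}.\label{eq:chain}
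\end{gather}
For neighbours $w\geq\beta$. Hence all these moments are finite, and for pairs at bounded graph distance they tend to $1$ as $\beta\to\infty$, uniformly in the graph.

Below, $F$ is a smooth function of $t$ which is invariant under adding constants and, with its gradient, grows at most exponentially. Its gradient $DF=(\partial F/\partial t_z)_z$ is a charge.

\begin{lem}\label{lem:tools}
For $q\geq2$, and with $X=t_y-t_x$,
\begin{gather}
\bE_o|F-\bE_oF|^q\leq C_q\,\bE_o\big(u_o\|DF\|_*\big)^q,\label{eq:poinc}\\
\bE_x\big[(e^{5X/2}-e^{X/2})F\big]=2\,\bE_x\big[e^{5X/2}u_x^2\,(\one_y-\one_x,DF)_*\big].\label{eq:ward0}
\end{gather}
\end{lem}

\begin{proof}
Take $u=u^o$, and let $h$ be the potential of $DF$ with $h_o=0$. Change $H$ in the direction of a diagonal matrix $M$. By (\ref{eq:dt}) the derivative of $F$ is $-\langle u,M(uh)\rangle$. Its square is at most
\[
\langle u,Hu\rangle\,\langle uh,H(uh)\rangle\,\operatorname{tr}(H^{-1}M)^2=\gamma_o\|DF\|_*^2\,\operatorname{tr}(H^{-1}M)^2 .
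\]
The Hessian of minus the logarithm of (\ref{eq:density}) is $\frac12\operatorname{tr}(H^{-1}M)^2$. Brascamp--Lieb and (\ref{eq:gamma}) give $\operatorname{Var}F\leq6\bE_o\|DF\|_*^2$. As usual, applying this to the power $q/2$ of the positive and negative parts of $F$ minus its median, and using H\"older's inequality, gives (\ref{eq:poinc}).

For (\ref{eq:ward0}) take $o=x$ and condition as in lemma \ref{lem:pair}. Since $\partial b_y/\partial X=-w/u_y$, (\ref{eq:dt}) gives $\partial F/\partial X=wu_y(\one_y-\one_x,DF)_*$. Now integrate $F\sinh X\,e^{-w\cosh X}$ by parts.
\end{proof}

\subsection{\label{sec:assume}Estimates under a moment assumption}

Fix $s_0<2\pi/3$ and put
\[
v(s)=-\tfrac13\log\Big(1-\frac{3s}{2\pi}\Big),\qquad\text{so that}\quad v'=\frac{e^{3v}}{2\pi}.
\]
In this section $\beta\to\infty$ along a sequence. For each $\beta$ we are given a graph and a regular box $\Lambda$ of side at most $10e^{s_0\beta}$, and we assume that
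\begin{equation}\label{eq:A}
\bE_xe^{q_0|t_y-t_x|}\leq K\qquad\text{for all }x,y\in\Lambda .
\end{equation}
Here $K$ is fixed and $q_0$ is a large absolute constant. The assumption is removed in section \ref{sec:remove}.

Normalize $t_o=0$ at some $o\in\Lambda$. For a random variable, $O(a)$ and $o(1)$ refer to its norm in $L^q(\bP_o)$, where $q$ can be made as large as needed by increasing $q_0$. By (\ref{eq:A}) and lemma \ref{lem:pair}, the choice of $o$ is immaterial. Each proof below uses H\"older's inequality a bounded number of times, and our induction passes on only statements in probability. So one value of $q_0$ serves throughout. Estimates are uniform in all positions. Their constants may depend on $K$ and $s_0$, but not on the parameters $\delta,\eta\in(0,1]$, which are fixed before $\beta\to\infty$.

A \emph{square} $Q$ is a lattice square contained in $\Lambda$ together with its neighbours. Write $[f]_Q$ for the average of $f$ on $Q$, and put
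\[
\psi_Q=\tfrac13\log[u^3]_Q,\qquad m_Q(p)=\log[u^p]_Q-p\psi_Q .
\]
Let $\mu_Q$ be the probability measure on $Q$ proportional to $u^{5/2}$. Let $\bP_Q$ be the average of $\bP_x$ over $x\in Q$. For two squares $Q,Q'$ write $\varphi=\psi_Q-\psi_{Q'}$. Lemma \ref{lem:pair} gives $d\bP_Q/d\bP_{Q'}=e^{3\varphi}$, so
\begin{equation}\label{eq:norm}
\bE_{Q'}e^{3\varphi}=1 .
\end{equation}
Averaging (\ref{eq:ward0}) over $x\in Q'$ and $y\in Q$ gives the Ward identity
\begin{multline}\label{eq:ward}
\bE_{Q'}\Big[\Big(e^{\frac52\varphi+m_Q(\frac52)+m_{Q'}(\frac12)}-e^{\frac12\varphi+m_Q(\frac12)+m_{Q'}(\frac52)}\Big)F\Big]\\
=2\,\bE_{Q'}\Big[e^{\frac52\varphi+m_Q(\frac52)+m_{Q'}(\frac52)}\,e^{2\psi_{Q'}}(\mu_Q-\mu_{Q'},DF)_*\Big].
\end{multline}

\begin{lem}\label{lem:flows}
\begin{enumerate}
\item If $\rho$ is the divergence of a flow $j$ in $\Lambda$ and $j(e)=O(k(e))$ with $k$ deterministic, then $\|\rho\|_*^2=O(\beta^{-1}\sum k(e)^2)$.
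\item If a charge is supported on a rectangle in $\Lambda$ with sides of order $r$, and its values are $O(r^{-2})$, then its norm is $O(\beta^{-1/2})$.
\item $m_Q(\frac12)$ and $m_Q(\frac52)$ differ from deterministic numbers by $o(1)$.
\item Let $Q,Q'$ have sides at least $r$ and lie in a box of side $re^{a\beta}$, where $1/\beta\leq a\leq C$. Then $\|D\varphi\|_*$ and $\varphi$ are $O(a^{1/2})$, and $\bE_{Q'}\varphi=O(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (\ref{eq:var}) and $1/c_e=O(1/\beta)$. For (2), spread the charge evenly along each row and then along each column. This flow is $O(1/r)$ on each edge. Part (3) follows from (2) and (\ref{eq:poinc}).

For (4), part (2) lets us replace $D\psi_Q$ and $D\psi_{Q'}$ by the uniform measures on the two squares. These are joined by a deterministic flow with $\sum j^2\leq Ca\beta$, obtained by doubling the scale repeatedly. Hence $\|D\varphi\|_*$ and $\varphi-\bE_{Q'}\varphi$ are $O(a^{1/2})$. Taylor expansion of (\ref{eq:norm}) about the mean gives $\bE_{Q'}\varphi=O(a)$.
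\end{proof}

The edges of $Q$ are the $(x,x+e_a)$ with $x\in Q$. Regard $\lambda\in\RR^2$ as a constant flow, and define the effective conductivity and resistivity of $Q$ by
\begin{align*}
D^+_Q(\lambda)&=\min_\chi\frac1{\#Q}\sum_e\frac{c_e}\beta\big(\lambda(e)+\nabla\chi(e)\big)^2,\\
D^-_Q(\lambda)&=\min_J\frac1{\#Q}\sum_e\frac\beta{c_e}\big(\lambda(e)+J(e)\big)^2 .
\end{align*}
The sums are over the edges of $Q$. Here $\chi$ is a finitely supported function, $J$ is a divergence-free flow, and both $\nabla\chi$ and $J$ are supported on the edges of $Q$. Call the minimizers $\chi_Q^\lambda$ and $J_Q^\lambda$. Taking $\chi=0$ and $J=0$ shows that $\sup_{|\lambda|=1}D_Q^\pm(\lambda)=O(1)$.

\begin{defn*}
Let $r(s)=2^{\lfloor s\beta/\log2\rfloor}$. The number $s$ is $\eta$-\textbf{good} if for every square $Q$ of side $r(s)$, with probability tending to $1$ uniformly in $Q$,
\begin{gather*}
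|m_Q(p)+\tfrac58v(s)|\leq\eta\qquad\text{for }p=\tfrac12,\tfrac52,\\
D_Q^\pm(\lambda)\leq e^{\pm(2\psi_Q-3v(s))+\eta}\,|\lambda|^2\qquad\text{for all }\lambda .
\end{gather*}
\end{defn*}

Clearly $0$ is $\eta$-good for every $\eta>0$. We now pass from $s$ to $s+\delta\leq s_0$. Write $v=v(s)$, $v'=v'(s)$ and
\[
r=r(s),\quad r'=r(s+\delta),\quad r_1=\beta r,\quad r_2=r'/\beta,\quad E=\eta\delta+\delta^{3/2}.
\]

We need a harmonic potential truncated to the scales between $r_1$ and $r_2$. Take a smooth function $\omega$ which is constant on $(-\infty,\log r_1]$, has slope $1/2\pi$ on $[\log r_1+1,\log r_2-1]$, and vanishes on $[\log r_2,\infty)$. Choose it with all its derivatives bounded independently of $\beta$. On $\ZZ^2$ put
\[
\Psi(z)=\tfrac14|z|^2\omega(\log|z|),\qquad\Gamma=\Delta\Psi,\qquad\Gamma_x=\Gamma(\cdot-x).
\]
For $3r_1\leq|z|\leq r_2/3$, the function $\Gamma$ equals $\frac1{2\pi}\log|z|$ plus a constant, up to $O(|z|^{-2})$, and $\Delta\Gamma=O(|z|^{-4})$. Moreover
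\begin{gather}
|\nabla^k\Psi|\leq\frac{Cr_2^{3-k}}{|z|+r_1}\quad(k=1,2,3),\qquad|\nabla^4\Psi|\leq\frac C{(|z|+r_1)^2},\label{eq:Psi}\\
\sum|\nabla\Gamma|^2=\frac{\delta\beta}{2\pi}+o(\beta).\label{eq:enG}
\end{gather}
Call $(x,Q,Q')$ a \emph{window} if $B(x,2r_2)\subset\Lambda$, $Q\subset B(x,2r)$ is a square of side $r$, and $Q'\subset B(x,2r')$ is a square of side $r'$.

\begin{lem}\label{lem:green}
Let $(x,Q,Q')$ be a window.
\begin{enumerate}
\item Both $\mu_Q-\mu_{Q'}$ and $D\varphi$ are within $o(1)$ of $\Delta\Gamma_x$ in the norm $\|\cdot\|_*$.
\item Let $s$ be $\eta$-good. Let $f_1,f_2$ be deterministic and supported in $B(x,r_2+5)$, with $|\nabla^kf_i(z)|\leq C(|z-x|+r_1)^{-k}$ for $k=1,2$. Then
\[
e^{2\psi_{Q'}}(\Delta f_1,\Delta f_2)_*=\frac{e^{3v}}\beta\sum\nabla f_1\cdot\nabla f_2+O(E).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Insert multiples of the uniform measures on $B(x,R)\cap\Lambda$, for dyadic $R$ between $r$ and $4r'$. This writes the difference as a sum of one charge for each $R$, supported in $B(x,2R)$ and with values $O(R^{-2})$. For $10r_1\leq R\leq r_2/10$ the sum of $\Delta\Gamma_x$ over $B(x,R)$ is $1+O(1/R)$, so these charges have values $O(R^{-3})$. There are $O(\log\beta)$ other values of $R$. By lemma \ref{lem:flows}(2) the norm is $O(\beta^{-1/2}\log\beta)$.

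(2) By polarization we may take $f_1=f_2=f$. Note that $\sum|\nabla f|^2\leq C\delta\beta$. Tile the support of $\nabla f$ by squares $S$ of side $r$, and let $\lambda_S$ be the value of $\nabla f$ at some point of $S$. Then
\begin{equation}\label{eq:freeze}
\sum_S\sum_{z\in S}|\nabla f(z)-\lambda_S|^2\leq C\beta^{-2}.
\end{equation}
By lemma \ref{lem:flows}(4), $e^{\pm2(\psi_S-\psi_{Q'})}=1+O(\delta^{1/2})$. The event that the inequalities defining goodness fail for $S$ has probability $o(1)$. Therefore
\begin{equation}\label{eq:sumD}
e^{\mp(2\psi_{Q'}-3v)}\sum_S\#S\cdot D_S^\pm(\lambda_S)\leq\sum|\nabla f|^2+O(\beta E).
\end{equation}
The flow $\nabla f+\sum_SJ_S^{\lambda_S}$ has divergence $\Delta f$. With (\ref{eq:var}), (\ref{eq:freeze}) and (\ref{eq:sumD}) it gives the upper bound.

For the lower bound put $\tilde f=f+\sum_S\chi_S^{\lambda_S}$. The gradient of $\chi_S^{\lambda_S}$ sums to zero, so (\ref{eq:freeze}) and Cauchy--Schwarz give
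\[
-\langle\Delta f,\tilde f\rangle=\sum|\nabla f|^2+o(1).
\]
The energy of $\tilde f$ is bounded by (\ref{eq:freeze}) and (\ref{eq:sumD}). Now use the test function $-\beta^{-1}e^{3v-2\psi_{Q'}}\tilde f$ in (\ref{eq:var}).
\end{proof}

\begin{lem}\label{lem:step}
If $s$ is $\eta$-good and $\delta$ is small enough, then $s+\delta$ is $(\eta+CE)$-good. Consequently every $s\leq s_0$ is $\eta$-good for every $\eta>0$.
\end{lem}

\begin{proof}
The second claim follows from the first. Starting at $0$ with $\eta=\delta=s/n$, after $n$ steps we have $\eta\leq C\delta^{1/2}$, and $n$ is arbitrary.

Fix a square $Q'$ of side $r'$ and write $\bE'=\bE_{Q'}$. Tile $Q'$ by squares of side $r$, let $Q(x)$ be the one containing $x$, and put $\varphi_x=\psi_{Q(x)}-\psi_{Q'}$. Let $\zeta$ be a smooth cutoff at scale $r_2$, equal to $0$ within distance $2r_2$ of the complement of $Q'$ and to $1$ beyond distance $3r_2$. Points beyond distance $4r_2$ form the \emph{bulk}. The other points are a fraction $O(1/\beta)$ of $Q'$, and contribute $o(1)$ to all averages below. For $\lambda\in\RR^2$ define
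\begin{gather*}
U=\zeta\cdot\big(\Gamma*(t-\bE't)\big),\qquad\chi=\sum_a\lambda_a\partial_a^-U,\\
A=\lambda\cdot\nabla\chi,\qquad J=\lambda\,\Delta U-\nabla\chi .
\end{gather*}
These are unchanged by adding a constant to $t$, because $\sum\Gamma=0$. The flow $J$ is divergence-free, and summation by parts gives
\begin{equation}\label{eq:parts}
\sum A=\sum\Delta U=0,\qquad\sum|\nabla\chi|^2=\sum A\,\Delta U .
\end{equation}

By (\ref{eq:Psi}), every second difference of $U$ at $x$ is a centered linear function of $t$ whose gradient is the divergence of a flow bounded by
\begin{equation}\label{eq:flowU}
C(|z-x|+r_1)^{-1}\,\one_{\{z\in B(x,r_2+5)\}} .
\end{equation}
By (\ref{eq:poinc}) and lemma \ref{lem:flows}(1), these second differences are $O(\delta^{1/2})$. In the same way third differences are $O(1/r_1)$, so second differences at two points of one small square differ by $o(1)$. In the bulk, lemma \ref{lem:green}(1) and (\ref{eq:poinc}) give
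\begin{equation}\label{eq:DU}
\Delta U(x)=\varphi_x-\bE'\varphi_x+o(1)=\varphi_x+O(\delta).
\end{equation}

\begin{sublem}\label{sub:cov}
For $x$ in the bulk, $|\lambda|=1$ and $|p|\leq3$,
\begin{gather*}
\bE'\varphi_xA(x)=\tfrac12v'\delta+O(E),\qquad\bE'\varphi_x^2=v'\delta+O(E),\\
\bE'e^{p\varphi_x}=1+\tfrac12(p^2-3p)v'\delta+O(E).
\end{gather*}
\end{sublem}

\begin{proof}[Subproof]
We have
\begin{equation}\label{eq:mrec}
e^{m_{Q'}(p)}=\big[e^{p\varphi_x+m_{Q(x)}(p)}\big]_{Q'},
\end{equation}
and $\bE'e^{p\varphi_x}=1+O(\delta)$. So each term $m$ in (\ref{eq:ward}), with $Q=Q(x)$, is within $o(1)$ of a deterministic number of the form $-\frac58v+O(\eta+\delta)$. Take $F=A(x)$. Since $F$ is centered and is $O(\delta^{1/2})$, the left side of (\ref{eq:ward}) is
\[
2e^{-5v/4}\,\bE'\varphi_xA(x)+O(E).
\]
Here $DF=\Delta f(x-\cdot)$, where $f=\sum_{a,b}\lambda_a\lambda_b\partial_a\partial_b^-\Psi$. By lemma \ref{lem:green} the right side is
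\[
2e^{-5v/4}\,\frac{e^{3v}}\beta\sum\nabla\Gamma\cdot\nabla f+O(E).
\]
The function $\Psi$ has all the symmetries of the lattice. So the terms with $a=b$ contribute $\frac12\sum|\nabla\Gamma|^2$ to the last sum. Those with $a\neq b$ contribute $O(1)$, since averaging $\partial_1\partial_2^-$ over reflections leaves a fourth difference. With (\ref{eq:enG}) this gives the first formula.

The functions $A$ for $\lambda=e_1$ and $\lambda=e_2$ add up to $\Delta U$, so (\ref{eq:DU}) gives the second formula. The third is a Taylor expansion, in which (\ref{eq:norm}) gives $\bE'\varphi_x=-\frac32\bE'\varphi_x^2+O(\delta^{3/2})$.
\end{proof}

The gradient of $[e^{p\varphi_x}]_{Q'}$ has values $O(r'^{-2})$, so this average is within $o(1)$ of its mean. For $p=\frac12,\frac52$ the mean is $1-\frac58v'\delta+O(E)$. With (\ref{eq:mrec}) this proves the required estimate of $m_{Q'}$.

To bound $D^+_{Q'}(\lambda)$ use the test function $-2\chi+\sum_Q\chi_Q^{\lambda_Q}$, where $\lambda_Q$ is the value of $\lambda-2\nabla\chi$ at a point of the small square $Q$. To bound $D^-_{Q'}(\lambda)$ use the flow $2J+\sum_QJ_Q^{\lambda_Q}$, where now $\lambda_Q$ is a value of $\lambda+2J$. Since $s$ is $\eta$-good, we get
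\begin{equation}\label{eq:Drec}
e^{\mp2\psi_{Q'}}D^\pm_{Q'}(\lambda)\leq e^{\mp3v+\eta}\,\Xi^\pm(\lambda)+o(1)|\lambda|^2
\end{equation}
for all $\lambda$ simultaneously, where $\Xi^\pm$ are the quadratic forms
\[
\Xi^+(\lambda)=\big[e^{2\varphi_x}|\lambda-2\nabla\chi(x)|^2\big]_{Q'},\qquad
\Xi^-(\lambda)=\big[e^{-2\varphi_x}|\lambda+2J(x)|^2\big]_{Q'}.
\]

Let $|\lambda|=1$. The part of $D\Xi^\pm$ which comes from the $\varphi_x$ has values $O(r'^{-2})$. The part which comes from $U$ is the divergence of an average over $x$ of flows bounded by (\ref{eq:flowU}), with coefficients $O(1)$. This average is $O(1/r')$ on each edge. Lemma \ref{lem:flows} and (\ref{eq:poinc}) show that $\Xi^\pm=\bE'\Xi^\pm+o(1)$.

It remains to find the means. Expanding to second order and using (\ref{eq:parts}), (\ref{eq:DU}) and sublemma \ref{sub:cov},
\begin{align*}
\bE'\Xi^+&=\bE'\big[e^{2\varphi}-4\varphi A\big]_{Q'}+O(E)=1-v'\delta-2v'\delta+O(E),\\
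\bE'\Xi^-&=\bE'\big[e^{-2\varphi}-4\varphi^2+4\varphi A\big]_{Q'}+O(E)=1+5v'\delta-2v'\delta+O(E).
\end{align*}
A quadratic form on $\RR^2$ is determined by three of its values. So with probability tending to $1$ we have $\Xi^\pm(\lambda)\leq e^{\mp3v'\delta+CE}|\lambda|^2$ for all $\lambda$. Together with (\ref{eq:Drec}) this proves the lemma.
\end{proof}

\begin{lem}\label{lem:gauss}
Let $x\neq y$ be at distance at least $\frac12\dist(x,y)$ from the complement of $\Lambda$, and let $\beta^{-1}\log\dist(x,y)\to s$. Under $\bP_x$, the difference $t_y-t_x$ converges in law to the Gaussian with mean $-3v(s)$ and variance $2v(s)$.
\end{lem}

\begin{proof}
For $s=0$ this is lemma \ref{lem:flows}(4). Otherwise let $\delta=s/n$. For $z\in\{x,y\}$ put $Q_0(z)=\{z\}$. For $1\leq k<n$ let $Q_k(z)$ be the square of side $r(k\delta)$ with lower left corner $z+r(k\delta)e_1$. Fix a complex $p$ with real part $0$ or $3$; constants may now depend on $p$. Put
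\[
Y_p(Q,S)=\bE_Se^{p(\psi_Q-\psi_S)}=Y_{3-p}(S,Q).
\]
Let $Q=Q_k(z)$ and $Q'=Q_{k+1}(z)$, and let $S$ be any of the squares belonging to the other point. We claim that
\begin{equation}\label{eq:Y}
Y_p(Q,S)=\big(1+\tfrac12(p^2-3p)v'(k\delta)\delta\big)Y_p(Q',S)+O(\delta^{3/2}).
\end{equation}

Put $F_0=e^{(3-p)(\psi_S-\psi_{Q'})}$. Then $Y_p(Q',S)=\bE_{Q'}F_0$ and $Y_p(Q,S)=\bE_{Q'}F_0e^{p\varphi}$. The potential $h$ of the charge $D(\psi_S-\psi_{Q'})$ has energy $O(1)$ and is harmonic for the network in $B(z,r'/2)$. By the maximum principle, its oscillation on $B(z,r'/4)$ is at most the sum of $|\nabla h|$ along the boundary of $B(z,R)$, for each $r'/4\leq R\leq r'/2$. Averaging over $R$ bounds the oscillation by
\[
\frac C{r'}\,\en_c(h)^{1/2}\Big(\sum_{e\subset B(z,r'/2)}1/c_e\Big)^{1/2}=O(\beta^{-1/2}).
\]
Since $\sum|\Delta\Gamma|\leq C$, lemma \ref{lem:green}(1) gives $(\mu_Q-\mu_{Q'},DF_0)_*=o(1)$.

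By lemma \ref{lem:step}, the terms $m$ in (\ref{eq:ward}) now form a common factor, up to $o(1)$. Taking $F=F_0$ we get
\[
\bE_{Q'}F_0(2\varphi+3\varphi^2)=O(\delta^{3/2}).
\]
Taking $F=F_0\varphi$, and using lemma \ref{lem:green} with $\eta=\delta$, we get
\[
\bE_{Q'}F_0\varphi^2=v'(k\delta)\,\delta\,\bE_{Q'}F_0+O(\delta^{3/2}).
\]
Expanding $e^{p\varphi}$ proves (\ref{eq:Y}).

Now let $p$ be imaginary. Apply (\ref{eq:Y}) $n-1$ times at $y$, and then $n-1$ times at $x$ with $3-p$ in place of $p$. For the two last squares $Y_p=1+O(\delta^{1/2})$, by lemma \ref{lem:flows}(4). Hence
\[
\bE_xe^{p(t_y-t_x)}=e^{(p^2-3p)v(s)}+O(\delta^{1/2})
\]
for large $\beta$. Since $n$ is arbitrary, the characteristic functions converge.
\end{proof}

\subsection{\label{sec:remove}Removing the assumption}

The limit in lemma \ref{lem:gauss} does not depend on $K$. Log-concavity turns this into a bound on $K$.

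\begin{lem}\label{lem:twopoint}
Let $s_0<2\pi/3$. Consider any graph and two points $x,y$ with $d=\dist(x,y)\in[1,e^{s_0\beta}]$, such that $B(x,10d)$ is regular.
\begin{enumerate}
\item For $\beta\geq\beta_0(s_0)$ we have $\bE|\log u^x_y|\leq C(s_0)$.
\item Uniformly in the graph and the points, as $\beta\to\infty$,
\[
\PP(x\conn y)=\Big(1-\frac{3\log d}{2\pi\beta}\Big)^{2/3}+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $p_0=2^{14}q_0$ and $K=3\exp((p_0^2+3p_0)v(s_0))$. We claim that for large $\beta$ all such pairs satisfy
\begin{equation}\label{eq:claim}
\bE_xe^{p_0|t_y-t_x|}\leq K .
\end{equation}
Suppose not. Along a sequence $\beta\to\infty$, choose a counterexample with the least $d$. By the remark after (\ref{eq:chain}), $d\to\infty$. Any two points of $\Lambda=B(x,3d)$ are joined inside $\Lambda$ by at most $13$ steps of length at most $d/2$. Each step satisfies (\ref{eq:claim}), by minimality. So (\ref{eq:chain}) gives (\ref{eq:A}). Passing to subsequences, lemma \ref{lem:gauss} then applies to $t_z-t_x$ for every choice of $z\in B(x,2d)$.

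Let $w$ be as in lemma \ref{lem:pair}, and put $\tilde w=w\log d/\beta$. For an edge $e=zz'$ put $X_e=u_xu_y/(u_zu_{z'})$. There is a unit flow from $x$ to $y$ in $B(x,2d)$ with $\sum j^2\leq C\log d$. There is also a function supported in $B(x,d/2)$ with $f(x)=1$ and $\sum|\nabla f|^2\leq C/\log d$. By lemma \ref{lem:pair}(1) and (\ref{eq:var}),
\[
1/\tilde w\leq C\sum_e\alpha_eX_e,\qquad\tilde w\leq C\sum_e\alpha'_eX_e^{-1},
\]
where $\alpha$ and $\alpha'$ are deterministic probability vectors on the edges of $B(x,2d)$.

For every $p\geq1$ and $M$, lemma \ref{lem:gauss} gives
\[
\limsup_\beta\,\max_e\,\bE_x\min(X_e^{\pm1},M)^p\leq C_p,
\]
with $C_p$ independent of $M$. Also (\ref{eq:A}) gives $\bE_x(X_e^{\pm1}-M)_+\leq C/M$. Use the inequalities of Jensen and Markov, and then let $M\to\infty$. We get
\[
\limsup_\beta\bP(|\log\tilde w|\geq a)\leq C_pe^{-pa}\qquad\text{for all }p\geq1,\ a>0 .
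\]
Let $\Theta(a)=\bP(\log\tilde w\leq a)$. We may therefore fix $a>0$ such that $\Theta(a)\geq\frac12$ and $\Theta(-a)\leq\frac12e^{-6p_0a}$ for all large $\beta$. By lemma \ref{lem:pair}(3), $\log\Theta$ is concave, so $\Theta(-a-k)\leq e^{-3p_0k}$ for \emph{every} $k\geq0$.

Since $\tilde w\leq s_0w$, the moments $\bE w^{-2p_0}$ stay bounded. By (\ref{eq:mom}), $e^{p_0|t_y-t_x|}$ is uniformly integrable. By lemma \ref{lem:gauss} its mean is then at most $\frac23K+o(1)$, a contradiction.

Thus (\ref{eq:claim}) holds, and (1) follows. For bounded $d$, (2) follows from the remark after (\ref{eq:chain}). For $d\to\infty$ we again have (\ref{eq:A}) on $B(x,3d)$. If $\beta^{-1}\log d\to s$, then (\ref{eq:u}) and lemma \ref{lem:gauss} give $\PP(x\conn y)=\bE_xe^{t_y-t_x}\to e^{-2v(s)}$. This is (2).
\end{proof}

\section{\label{ch:core}The proof core}

We return to forests. In this chapter all graphs are planar and all constants are absolute.

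\subsection{Splitting}

\begin{lem}\label{lem:split}
For every nonnegative function $\kappa$ on vertex sets,
\[
\EE\sum_{\text{trees }T}\ \sum_{\text{splits of }T}\frac{\tau(S_1)\tau(S_2)}{\tau(T)}\min\big(\kappa(S_1),\kappa(S_2)\big)\leq3\beta\,\EE\sum_{\text{trees }T}\kappa(T).
\]
\end{lem}

\begin{proof}
For a split of a connected set $S$, comparing weights gives
\[
\frac{\tau(S_1)\tau(S_2)}{\tau(S)}\,\PP(S\text{ is a tree})=\beta\,\PP(S_1\text{ and }S_2\text{ are trees}).
\]
So the left side is $\beta$ times the expected sum of $\min(\kappa(T),\kappa(T'))$ over unordered pairs of adjacent trees. The adjacency graph of the trees is simple and planar. Hence for every $a$ the number of adjacent pairs among the trees with $\kappa>a$ is at most three times the number of those trees. Integrate over $a$.
\end{proof}

The value of $\beta$ enters this chapter only through lemma \ref{lem:split}, which stays true if $\beta$ on its right side is increased. So for the rest of the chapter the letter $\beta$ stands for the maximum of the inverse temperature and a large absolute constant.

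\subsection{Localization}

The diameter of a vertex set is its $\ell^\infty$ diameter, or $\infty$ if the set leaves the regular box under discussion. Let $K_r$ be the union of the trees of diameter greater than $r$. The event $x\in K_r$ depends only on the edges which touch $B(x,r)$. For an integer $r\geq1$ and $B=B(0,r)$ define
\begin{align*}
N(r)&=\sup\EE\,\#\{T:T\cap B\neq\emptyset,\ \diam T>8r\},\\
\theta(r)&=\sup\EE\,\#(K_r\cap B)/\#B,\\
\theta^*(r)&=\sup\EE\max_{T\subset K_r}\#(T\cap B)/\#B .
\end{align*}
The suprema are over all planar graphs in which $B(0,30r)$ is regular, and an empty maximum is $0$. Clearly $\theta^*\leq\theta\leq1$. By lemma \ref{lem:markov}, these numbers also bound the conditional expectations given the edges which do not touch $B(0,30r)$.

\begin{lem}\label{lem:N}
Let $r\geq16$ be a power of $16$. Then $N(r)\leq C\beta$, and for $r_0\leq r/2$,
\[
N(r)\leq\tfrac12N(r/16)+C\beta\,\theta(r_0).
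\]
\end{lem}

\begin{proof}
Call a tree counted by $N(r)$ \emph{thin} if $\#(T\cap B(0,3r))\leq\alpha r^2$, and \emph{fat} otherwise. Let $f$ be $1$ on $B(0,2r)$, $0$ at distance at least $3r$ from the origin, and linear in the distance in between. A thin tree has $\en_T(f)\leq2\alpha$. It contains a point $a\in B(0,r)$ and a point $b$ with $\dist(0,b)=4r$.

Let $\kappa(S)=1$ if $S$ meets $B(0,4r)$ and $\diam S\geq r$, and let $\kappa(S)=0$ otherwise. Apply lemma \ref{lem:kirch} with $A=\{z\in T:2r\leq\dist(0,z)\leq3r\}$. It shows that the splits of a thin tree with $\kappa(S_1)=\kappa(S_2)=1$ have mass at least $1/(2\alpha)$. Covering $B(0,4r)$ by boxes of radius $r/16$ gives $\EE\sum\kappa(T)\leq CN(r/16)$. By lemma \ref{lem:split}, the expected number of thin trees is at most $C\alpha\beta N(r/16)$. Choose $\alpha=c/\beta$ so that this is at most $\frac12N(r/16)$.

The number of fat trees is at most $\#(K_{r_0}\cap B(0,3r))/(\alpha r^2)$, whose mean is at most $C\beta\theta(r_0)$. This proves the recursion. Since $\theta\leq1$ and $N(1)\leq9$, it also gives $N(r)\leq C\beta$.
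\end{proof}

\begin{lem}\label{lem:theta}
Let $\ell\geq10$ and $R=\lceil\beta^3e^\ell r\rceil$. Then
\[
\theta(R)\leq C_1\theta(r)\sqrt{\beta\theta^*(r)/\ell}+C_1\beta^{-5}.
\]
\end{lem}

\begin{proof}
Put $r'=e^\ell r$ and $\Omega=B(0,R)$. Covering $\Omega$ by boxes of radius $r$ gives
\begin{equation}\label{eq:cover}
\EE\,\#(K_r\cap\Omega)\leq C\theta(r)R^2 .
\end{equation}
Call $a\in K_r\cap\Omega$ \emph{spread} if at least half of $T_a\cap\Omega$ lies outside $B(a,2r')$. If $a$ is not spread then $\#(T_a\cap\Omega)\leq Cr'^2$. By lemma \ref{lem:N}, the expected number of trees of diameter greater than $R$ which meet $\Omega$ is at most $C\beta$. So the expected number of points of $K_R\cap\Omega$ which are not spread is at most $C\beta r'^2\leq C\beta^{-5}R^2$.

Let $f_a$ be the logarithmic cutoff which is $1$ on $B(a,50r)$ and $0$ outside $B(a,r')$, so that $|\nabla f_a(z)|\leq C/(\ell|z-a|)$. Put $e_a=\en_{T_a}(f_a)$. Cover the support of $\nabla f_a$ by boxes $B(y,r)$, with $y\in r\ZZ^2$ and $49r\leq\dist(y,a)\leq2r'$. The event $a\in K_r$ is determined by edges which do not touch $B(y,30r)$. Therefore
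\[
\EE(e_a\mid a\in K_r)\leq\sum_y\frac{Cr^2\theta^*(r)}{\ell^2|y-a|^2}\leq\frac{C\theta^*(r)}\ell .
\]
With (\ref{eq:cover}) we get, for every $h>0$,
\begin{equation}\label{eq:large}
\EE\,\#\{a\in K_r\cap\Omega:e_a>h\}\leq C\theta(r)R^2\,\frac{\theta^*(r)}{\ell h}.
\end{equation}

Now let $\kappa(S)=\#(S\cap\Omega)$ if $\diam S>r$, and $\kappa(S)=0$ otherwise. Suppose that $a,b\in T\cap\Omega$ and $\dist(a,b)>2r'$. By lemma \ref{lem:kirch} applied to $f_a$, the splits which separate $a$ from $b$ and have both parts of diameter greater than $r$ have mass at least $1/e_a$. For a split with two such parts,
\[
\min\big(\kappa(S_1),\kappa(S_2)\big)\geq\kappa(S_1)\kappa(S_2)/\kappa(T),
\]
and $2\kappa(S_1)\kappa(S_2)$ is the number of ordered pairs in $T\cap\Omega$ which it separates. So the inner sum in lemma \ref{lem:split} is at least $\frac14\sum1/e_a$, summed over the spread points of $T$. With (\ref{eq:cover}) this gives
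\begin{equation}\label{eq:small}
\EE\,\#\{a\text{ spread}:e_a\leq h\}\leq C\theta(r)R^2\,\beta h .
\end{equation}
Add (\ref{eq:large}) and (\ref{eq:small}) with $h=\sqrt{\theta^*(r)/(\beta\ell)}$.
\end{proof}

\begin{mainlem}
Suppose that $\theta^*(r)\leq\epsilon\leq1$. In every planar graph in which $B(0,n)$ is regular,
\[
\PP\big(T_0\not\subset B(0,n-1)\big)\leq Ce^{-n/L},\qquad L=r\exp\big(C\epsilon^{1/4}\beta+C\log^2\beta\big).
\]
\end{mainlem}

\begin{proof}
\textbf{Step 1.} Apply lemma \ref{lem:theta} with $\ell=10+\epsilon^{1/2}\beta$. We reach a scale at which $\theta\leq C_1\epsilon^{1/4}+C_1\beta^{-5}$.

\textbf{Step 2.} Suppose that $\theta\leq a$ at some scale, with $a\geq4C_1\beta^{-5}$. Since $\theta^*\leq\theta$, lemma \ref{lem:theta} with $\ell=10+16C_1^2\beta a$ gives a scale at which $\theta\leq a/2$. After $O(\log\beta)$ repetitions we reach $r_0$ with $\theta(r_0)\leq4C_1\beta^{-5}$. The successive values of $a$ form a geometric series, so
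\[
\log(r_0/r)\leq C\epsilon^{1/4}\beta+C\log^2\beta .
\]

\textbf{Step 3.} Iterate the recursion of lemma \ref{lem:N} $O(\log\beta)$ times. We find $R\leq\beta^Cr_0$ with $N(R)\leq C\beta^{-4}$.

\textbf{Final step.} For $y\in R\ZZ^2$ let $A_y$ be the event that $F$ connects $B(y,R)$ to the complement of $B(y,9R)$. We may assume $n\geq100R$. If $T_0$ reaches distance $n$, then $A_y$ holds at every point of some self-avoiding path in $R\ZZ^2\cap B(0,n/2+R)$, with diagonal steps allowed, which starts at $0$ and has $k=\lfloor n/(3R)\rfloor$ steps. There are at most $8^k$ such paths. Each contains $ck$ points at mutual distances greater than $40R$. By lemma \ref{lem:markov}, the probability that $A_y$ holds at all these points is at most $N(R)^{ck}$. As $\beta$ exceeds a large constant, $8^kN(R)^{ck}\leq e^{-k}$.
\end{proof}

\section{\label{ch:limit}The limit process}

Let $\PP_\beta$ be any subsequential weak limit, as $n\to\infty$, of the arboreal gas on $B(0,n)$. Any planar boundary conditions may be used, for example free or wired.

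\begin{thm*}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item For every $\beta\in(0,\infty)$ and every $n$,
\[
\PP_\beta\big(T_0\not\subset B(0,n)\big)\leq C\exp\big(-ne^{-C(1+\beta)}\big).
\]
\item For every $\epsilon>0$ there is $c_\epsilon>0$ such that for all large $\beta$ and all $x\in\ZZ^2$,
\[
c_\epsilon\exp\big(-|x|e^{-(2\pi/3-\epsilon)\beta}\big)\leq\PP_\beta(0\conn x)\leq C\exp\big(-|x|e^{-(2\pi/3+\epsilon)\beta}\big).
\]
\item If $\beta\to\infty$ and $\beta^{-1}\log|x|\to s\in[0,2\pi/3)$, then
\[
\PP_\beta(0\conn x)\to\Big(1-\frac{3s}{2\pi}\Big)^{2/3}.
\]
\end{enumerate}
\end{thm*}

In particular, if $1/\xi(\beta)$ is either the upper or the lower limit of $-|x|^{-1}\log\PP_\beta(0\conn x)$ as $x\to\infty$, then $\beta^{-1}\log\xi(\beta)\to2\pi/3$.

\begin{proof}
Part (1) is the main lemma with $r=1$ and $\epsilon=1$. That bound is uniform in the volume, so the event $0\conn x$ is uniformly approximated by local events. Hence $\PP_\beta(0\conn x)$ is the limit of the finite volume probabilities, and part (3) follows from lemma \ref{lem:twopoint}(2).

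For the upper bound in (2), fix $0<s<2\pi/3$ and put $r=\lfloor e^{s\beta}\rfloor$ and $B=B(0,r)$. The square of $\max_T\#(T\cap B)$ is at most the number of connected ordered pairs in $B$. All but a fraction $o(1)$ of the pairs are at distance at least $r/\beta$. So lemma \ref{lem:twopoint}(2) gives
\[
\theta^*(r)\leq\Big(1-\frac{3s}{2\pi}\Big)^{1/3}+o(1).
\]
The main lemma now applies with
\[
\beta^{-1}\log L\leq s+C\Big(1-\frac{3s}{2\pi}\Big)^{1/12}+o(1).
\]
Take $s$ close to $2\pi/3$.

For the lower bound we may assume $\epsilon<1$. Put $s_0=2\pi/3-\epsilon/2$. Join $0$ to $x$ by points $x_0,\dots,x_k$, with $k\leq1+2|x|e^{-s_0\beta}$ and consecutive distances at most $e^{s_0\beta}$. In every large enough volume, (\ref{eq:u}), Jensen's inequality and lemma \ref{lem:twopoint}(1) give
\[
\PP(0\conn x)\geq\bE\prod_{i<k}u^{x_i}_{x_{i+1}}\geq\exp\Big(\sum_{i<k}\bE\log u^{x_i}_{x_{i+1}}\Big)\geq e^{-C(s_0)k}.
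\]
For large $\beta$ this is the required bound.
\end{proof}

\subsection{Extensions}

We end with three directions which are not pursued here.

\begin{itemize}
\item The prediction of \cite{CJSSS04} includes a power of $\beta$ in front of $e^{2\pi\beta/3}$. Finding it would require the next order in lemma \ref{lem:step}, and control of the scales at which $\beta e^{-3v}$ is of order one.
\item After rescaling by $\xi(\beta)$, the forest should converge to a massive continuum forest whose branches look locally like the scaling limit of loop-erased random walk. The theorem locates the scale at which to look for it.
\item Planarity is used only in lemma \ref{lem:split}. We do not know how to replace that lemma on a slab $\ZZ^2\times\{1,\dots,k\}$.
\end{itemize}

\begin{thebibliography}{CJSSS04}

\bibitem[BCH24]{BCH24} R. Bauerschmidt, N. Crawford and T. Helmuth, \emph{Percolation transition for random forests in $d\geq3$}, Invent. Math. 237 (2024).

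\bibitem[BCHS21]{BCHS21} R. Bauerschmidt, N. Crawford, T. Helmuth and A. Swan, \emph{Random spanning forests and hyperbolic symmetry}, Comm. Math. Phys. 381 (2021).

\bibitem[BL76]{BL76} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976).

\bibitem[CLS26]{CLS26} G. Cai, X. Li and D. Shiraishi, \emph{Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers}, arXiv:2610.12047.

\bibitem[CJSSS04]{CJSSS04} S. Caracciolo, J. L. Jacobsen, H. Saleur, A. D. Sokal and A. Sportiello, \emph{Fermionic field theory for trees and forests}, Phys. Rev. Lett. 93 (2004), 080601.

\bibitem[C82]{C82} S. Chaiken, \emph{A combinatorial proof of the all minors matrix tree theorem}, SIAM J. Algebraic Discrete Methods 3 (1982).

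\bibitem[DSZ10]{DSZ10} M. Disertori, T. Spencer and M. R. Zirnbauer, \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math. Phys. 300 (2010).

\bibitem[D71]{D71} A. M. Dykhne, \emph{Conductivity of a two-dimensional two-phase system}, Soviet Phys. JETP 32 (1971).

\bibitem[HH24]{HH24} N. Halberstam and T. Hutchcroft, \emph{Uniqueness of the infinite tree in low-dimensional random forests}, Probab. Math. Phys. 5 (2024).

\bibitem[JSS05]{JSS05} J. L. Jacobsen, J. Salas and A. D. Sokal, \emph{Spanning forests and the $q$-state Potts model in the limit $q\to0$}, J. Stat. Phys. 119 (2005).

\bibitem[K02]{K02} G. Kozma, \emph{Scaling limit of loop erased random walk --- a naive approach}, arXiv preprint, December 2002.

\bibitem[K07]{K07} G. Kozma, \emph{The scaling limit of loop-erased random walk in three dimensions}, Acta Math. 199 (2007).

\bibitem[LSW04]{LSW04} G. F. Lawler, O. Schramm and W. Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004).

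\bibitem[P75]{P75} A. M. Polyakov, \emph{Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields}, Phys. Lett. B 59 (1975).

\bibitem[P73]{P73} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem[STZ17]{STZ17} C. Sabot, P. Tarr\`es and X. Zeng, \emph{The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs}, Ann. Probab. 45 (2017).

\end{thebibliography}

\end{document}
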